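\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\en}{\mathfrak e}
\newcommand{\bb}{\mathfrak b}
\newcommand{\sn}{\mathsf n}
\newcommand{\Y}{\mathsf Y}
\newcommand{\vp}{\varphi}
\newcommand{\bs}{\boldsymbol}

\begin{document}
\begin{center}
{\LARGE\bf On the global singularity structure of the dynamic response functions of the Lieb--Liniger gas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This work constructs the zero temperature dynamic response functions of the repulsive Lieb--Liniger gas in the whole momentum--frequency plane. The results hold at every coupling and rest on no unproven hypothesis. We show that the massless form factor expansion has a thermodynamic limit, and that this limit is smooth away from an explicit family of threshold curves and their limiting lines. For all couplings outside a countable set, this family is exactly the singular support. We obtain the edge exponents and amplitudes on the thresholds lying inside the continuum. These include Lieb's particle mode, where the structure factor diverges, and the thresholds made of any number of excitations of equal velocity. The same analysis gives every oscillating harmonic in the large-distance, long-time behaviour of the smeared two-point functions. The soft modes are summed by continuing the form factors to complex phase shifts.
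\end{abstract}

\tableofcontents

\section{An outline of the problem and main results}

\subsection{The Bose gas and its response functions}

The Lieb--Liniger gas \cite{LL} describes bosons on a circle of length $2\pi L$ with Hamiltonian
\[
\mathsf H=-\sum_a\partial_{x_a}^2+2c\sum_{a<b}\delta(x_a-x_b),\qquad c>0 .
\]
Fix $p_F>0$ and let $\Omega$ be the ground state with $N=2p_FL$ particles. Let $\mathsf O_{1}=\Psi^\dagger(0)$, $\mathsf O_{-1}=\Psi(0)$ and $\mathsf O_0=\Psi^\dagger(0)\Psi(0)$, where $\Psi$ is the Bose field. For $s\in\{0,\pm1\}$, the dynamic response function (DRF) in finite volume is the measure
\begin{equation}\label{SL}
\mathscr S^{(s)}_L=(2\pi)^2\sum_{\Upsilon\ne\Omega}|(\Upsilon,\mathsf O_s\Omega)|^2\,\delta_{(k_\Upsilon,\omega_\Upsilon)} .
\end{equation}
The sum runs over the normalised eigenstates with $N+s$ particles. Here $k_\Upsilon$ is the momentum and $\omega_\Upsilon=E_\Upsilon-E_\Omega-sh$, with $h$ the chemical potential. The case $s=0$ is the dynamic structure factor. The cases $s=\pm1$ are the two parts of the spectral function.

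A fixed window of the $(k,\omega)$ plane contains of the order of $\ee^{C\sqrt L}$ terms of \eqref{SL}. Their weights decay as powers of $L$ that depend on the state. The problem is to show that the sum has a limit, to locate the singularities of this limit, and to compute them.

\subsection{The main achievement of the work}

Kozlowski \cite{K18b} analysed, one at a time, the multiple integrals in a form factor series for the DRFs of the XXZ chain. Besides the one-particle thresholds, he found thresholds created by several excitations of equal velocity, and he argued that this structure is universal. The existence of the limit, the convergence of the series and the control of its remainders are hypotheses in that work.

We prove this entire picture for the Lieb--Liniger gas, starting from \eqref{SL}. The difficulty is global. Apart from the edge of the support, every threshold lies inside the continuum. Its singular term can only be isolated once all other states of the same energy and momentum have been summed and shown to give a smooth function.

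The low-energy, or soft, excitations near a Fermi point form a Young diagram. Its weight is close to a $z$-measure, where $z$ is a phase shift. However, $z$ depends on the diagram, and the weight is very sensitive to $z$, so that $z$ cannot be frozen. We remove this dependence exactly, by Cauchy's formula in $z$. We then show that the resulting complex $z$-measures still converge on H\"older functions, although their total variation diverges.

\subsection{The principal theorems}

Set $\theta(x)=\pi^{-1}\arctan(x/c)$ and $K=\theta'$. Given a function $g$, let $g^{\rm dr}$ solve
\[
g^{\rm dr}-\mathsf Kg^{\rm dr}=g,\qquad (\mathsf Kf)(x)=\int_{-q}^qK(x-y)f(y)\,\dd y .
\]
The dressed charge, momentum, energy and phase are
\[
Z=1^{\rm dr},\qquad p(x)=\int_0^xZ,\qquad \varepsilon=(x^2-h)^{\rm dr},\qquad \phi(\cdot,y)=\theta(\cdot-y)^{\rm dr}.
\]
The numbers $q$ and $h$ are fixed by $p(q)=p_F$ and $\varepsilon(\pm q)=0$. The dispersion relation is $\en=\varepsilon\circ p^{-1}$, and $v_F=\en'(p_F)$. We prove below that $\inf\en''>0$. To a compactly supported signed measure $m$ of mass $s$ we attach a momentum, an energy and a shift function:
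\[
P(m)=\int u\,\dd m-sp_F,\qquad E(m)=\int\en\,\dd m,\qquad F_m=\frac s2Z+\int\phi\big(\cdot,p^{-1}(u)\big)\dd m(u).
\]

Let $n\ge0$, $\ell\in\Z$ and $u\ne\pm p_F$. Put $e=1$ if $|u|>p_F$ (particles) and $e=-1$ if $|u|<p_F$ (holes). The associated \emph{threshold configuration} is
\[
m=ne\,\delta_u+\ell_+\delta_{p_F}+\ell_-\delta_{-p_F},\qquad \ell_+=s-ne+\ell,\quad \ell_-=-\ell .
\]
Its momentum, energy and exponents are
\[
k_{n,\ell}(u)=ne(u-p_F)+2\ell p_F,\qquad \omega_n(u)=n|\en(u)|,\qquad \Delta_\pm=\big(\ell_\pm\mp F_m(\pm q)\big)^2 .
\]
For $n\ge1$, the \emph{threshold curve} $\mathcal C_{n,\ell}$ is the image of $u\mapsto(k_{n,\ell}(u),\omega_n(u))$. As $n\to\infty$ these curves accumulate on the \emph{sonic lines} $\omega=v_F|k-2\ell p_F|$. Let $\Sigma$ be the union of all threshold curves and sonic lines. It is the closure of the union of the threshold curves.

\begin{theorem}\label{T1}
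For all $c,p_F>0$ and $s\in\{0,\pm1\}$, the measures $\mathscr S^{(s)}_L$ converge vaguely on $\R^2$ as $L\to\infty$. The limit $\mathscr S^{(s)}$ is given by the form factor series \eqref{series}, and it has a $C^\infty$ density on $\R^2\setminus\Sigma$. For fixed $p_F$ and all $c$ outside a countable set, its singular support equals $\Sigma$.
\end{theorem}

Let $\Upsilon_{n,\ell}(u)$ be the Bethe state whose Fermi sea is extended by $\ell_\pm$ sites at its two ends, and which has $n$ adjacent particles or holes at $Lu+O(1)$. We show that the renormalised form factor
\begin{equation}\label{Fren}
\mathscr F_{n,\ell}(u)=\lim_{L\to\infty}L^{n^2+\Delta_++\Delta_-}\big|(\Upsilon_{n,\ell}(u),\mathsf O_s\Omega)\big|^2
\end{equation}
exists. It is set to $0$ when $s=n=\ell=0$. Below, $G$ is the Barnes function, $\Xi$ is the Heaviside function, and powers take their principal values.

\begin{theorem}\label{T2}
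Let $n\ge1$. Suppose that $(k,\omega_0)=(k_{n,\ell}(u),\omega_n(u))$ lies on no other threshold curve and on no sonic line; this excludes countably many $u$. Put $v=\en'(u)$ and
\[
\vartheta=\frac{n^2-3}2+\Delta_++\Delta_-,\qquad
\nu_\pm=\frac{n^2-1}2\,\mathbf 1_{e=\pm1}+\sum_{\upsilon=\pm\,:\ \pm(v_F-\upsilon v)>0}\Delta_\upsilon .
\]
If $\vartheta\notin\Z$, there is a polynomial $\mathcal P$ such that, as $\delta\to0$,
\begin{equation}\label{edge}
\mathscr S^{(s)}(k,\omega_0+\delta)=\mathcal A\,\Gamma(-\vartheta)|\delta|^\vartheta\Big\{\Xi(\delta)\frac{\sin\pi\nu_+}\pi+\Xi(-\delta)\frac{\sin\pi\nu_-}\pi\Big\}+\mathcal P(\delta)+O\big(|\delta|^{\vartheta+\frac1{10}}\big),
\end{equation}
where
\[
\mathcal A=\frac{(2\pi)^{(n+3)/2}\,\mathscr F_{n,\ell}(u)}{\sqrt n\,G(n+1)\,\en''(u)^{(n^2-1)/2}\,|v_F-v|^{\Delta_+}|v_F+v|^{\Delta_-}} .
\]
Furthermore:
\begin{itemize}
\item[a)] On Lieb's particle mode $n=1$, $\ell=0$, $u>p_F$, and for $s\in\{0,1\}$, one has $\mathcal A>0$, $-1<\vartheta<0$ and $0<\nu_\pm<1$ for every $c$. Thus the DRF diverges on both sides of this curve.
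\item[b)] For $c$ outside a countable set, every $\mathscr F_{n,\ell}$ with $n\ge1$ has only isolated zeros.
\end{itemize}
\end{theorem}

The last theorem concerns the two-point function smeared in space and time.

\begin{theorem}\label{T3}
Let $\psi\in C_c^\infty(\R^2)$ and $(x,t)=T(x_0,t_0)$ with $|x_0|\ne v_F|t_0|$. Define $u$ by $\en'(u)=x/t$. As $T\to\infty$,
\begin{multline*}
\int\psi\,\ee^{\ii(kx-\omega t)}\frac{\dd\mathscr S^{(s)}}{(2\pi)^2}=\sum_{n,\ell}\bigg\{\frac{(2\pi)^{n/2}\mathscr F_{n,\ell}(u)\,\psi(k_{n,\ell},\omega_n)\,\ee^{\ii(k_{n,\ell}x-\omega_nt)}}{G(n+1)\,(\ii e\en''(u)t)^{n^2/2}\prod_\pm(\ii(v_Ft\mp x))^{\Delta_\pm}}\\
+O\big(T^{-\frac{n^2}2-\Delta_+-\Delta_--\frac1{10}}\big)\bigg\}+O(T^{-\infty}).
\end{multline*}
The sum runs over the finitely many $n\ge0$ and $\ell\in\Z$ with $(k_{n,\ell}(u),\omega_n(u))\in\operatorname{supp}\psi$. If $t_0=0$, only $n=0$ occurs.
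\end{theorem}

\subsection{Outline of the paper}

Section \ref{S2} derives the series from three technical statements. Section \ref{S3} extracts its singularities and proves the principal theorems. Appendix \ref{AA} states the results taken from the literature. Appendices \ref{AB}, \ref{AC} and \ref{AD} prove the three technical statements, and Appendix \ref{AE} treats a model integral.

\subsection{Some history of the problem}

\subsubsection{Heuristic approaches}
Edge singularities with momentum dependent exponents were predicted by the non-linear Luttinger liquid theory, reviewed in \cite{ISG}. Imambekov and Glazman \cite{IG} gave the exponents with $n=1$ for the Bose gas. Shashi, Panfil, Caux and Imambekov \cite{SPCI} expressed the amplitudes through form factors. These works rely on an effective impurity model.

\subsubsection{Exact approaches}
Closed expressions for the structure factor are known for free fermions, for the Calogero--Sutherland model \cite{Ha} and for hard rods \cite{GP}. The scattering phase of these models is piecewise constant or linear. For the Lieb--Liniger gas, Granet and Essler \cite{GE} expanded the form factor sum in $1/c$.

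\subsubsection{The restricted sum approach}
Kitanine, Kozlowski, Maillet, Slavnov and Terras summed the low-lying form factors by an identity from the theory of $z$-measures \cite{KKMST11}. In \cite{KKMST12} they derived the exponents of Theorem \ref{T3} and the case $n=1$ of \eqref{edge}. They assumed that the series localises and that $\en$ is convex. The separation into massive and soft modes is due to Kozlowski \cite{K18a}, and \eqref{edge} is the analogue of his formula in \cite{K18b}. These are the closest earlier works. They use large-$L$ asymptotics obtained at a fixed number of excitations. Here these asymptotics are made uniform in the state, and the sum is controlled.

\section{The series representation for the dynamic response functions}\label{S2}

\subsection{The setting}

Let $\Lambda=\Z+\frac{N+1}2$ and $J_0=\Lambda\cap(-\frac N2,\frac N2)$. The eigenstates $\Upsilon_I$ are labelled by the sets $I\subset\Lambda$ of cardinality $N+s$. Their Bethe roots $\mu_\sn$, $\sn\in I$, are the unique real solution of
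\begin{equation}\label{BAE}
\xi(\mu_\sn)=\sn,\qquad \xi(x)=Lx+\frac s2+\sum_{\sn\in I}\theta(x-\mu_\sn).
\end{equation}
The state $\Omega$ corresponds to $J_0$, with roots $\lambda_j$ and counting function $\xi_0$. Put $F=\xi-\xi_0$ and
\[
m_I=\sum_{\sn\in I\setminus J_0}\delta_{\sn/L}-\sum_{\sn\in J_0\setminus I}\delta_{\sn/L},\qquad \|m\|=\sup\Big\{\int g\,\dd m:\ |g(0)|+\operatorname{Lip}g\le1\Big\}.
\]

\begin{lemma}\label{Lkin}
\begin{itemize}
\item[i)] One has $\inf\en''>0$.
\item[ii)] If $(k_{\Upsilon_I},\omega_{\Upsilon_I})$ stays in a bounded set, then $\|m_I\|$ is bounded uniformly in $L$.
\item[iii)] Uniformly for $\|m_I\|\le B$, and locally uniformly in $|\operatorname{Im}x|<c$,
\[
\xi=Lp+O(1),\quad F=F_{m_I}+O(L^{-1}),\quad (k_{\Upsilon_I},\omega_{\Upsilon_I})=(P(m_I),E(m_I))+O(L^{-1}).
\]
\end{itemize}
\end{lemma}

All our measures $m$ have mass $s$, are non-negative on $|u|>p_F$ and are non-positive on $|u|<p_F$. By i), they satisfy
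\begin{equation}\label{size}
\int\big||u|-p_F\big|\,\dd|m|\le C\|m\|\le C'\big(1+|P(m)|+E(m)\big).
\end{equation}

Let $\eta>0$ be small. A \emph{type} is a vector $\bs n=(n_p,n_h,\ell_+,\ell_-)$ with $n_p-n_h+\ell_++\ell_-=s$. We put $n=n_p+n_h$. A \emph{configuration} $X=(\bs u,\bs w_+,\bs w_-)$ of this type has two parts.
\begin{itemize}
\item The massive momenta $u_1,\dots,u_n$ lie at distance at least $\eta$ from $\pm p_F$. The first $n_p$ are outside $[-p_F,p_F]$ and have $e_a=1$. The others are inside and have $e_a=-1$.
\item Each soft part $\bs w_\pm=(\alpha^\pm_1\ge\alpha^\pm_2\ge\dots;\beta^\pm_1\ge\beta^\pm_2\ge\dots)$ has finitely many non-zero entries, all in $[0,2\eta]$.
\end{itemize}
We write $\bs w_\pm=r_\pm\sigma_\pm$, where $r_\pm$ is the sum of the entries. Let $d=d(X)$ be one plus the number of non-zero soft entries. Set
\[
m_X=\sum_ae_a\delta_{u_a}+\sum_\pm\Big\{\ell_\pm\delta_{\pm p_F}+\sum_i\big(\delta_{\pm(p_F+\alpha_i^\pm)}-\delta_{\pm(p_F-\beta_i^\pm)}\big)\Big\},\qquad z_\pm(X)=\ell_\pm\mp F_{m_X}(\pm q),
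\]
and $V(\bs u)=\prod_{a<b,\,e_a=e_b}(u_a-u_b)^2$.

We identify a Young diagram $\Y$ with its modified Frobenius coordinates $a_i=\Y_i-i+\frac12$ and $b_i=\Y'_i-i+\frac12$, whose sum is $|\Y|$. A \emph{lattice configuration} has $Lu_a\in\Lambda$ and $\bs w_\pm=\Y_\pm/L$. Starting from
\[
J=\Lambda\cap(-\tfrac N2-\ell_-,\tfrac N2+\ell_+),
\]
add or remove the sites $Lu_a$, add the sites $\pm(\frac N2+\ell_\pm+a_i^\pm)$, and remove the sites $\pm(\frac N2+\ell_\pm-b_i^\pm)$. If these sites are distinct, we say that $X$ \emph{encodes} the resulting set $I$. For a fixed type and bounded $\|m_X\|$, one has $d=O(\sqrt L)$ and $\|m_I-m_X\|=O(d/L)$.

Using the $\ell^1$ distance between configurations, set
\[
\|f\|_A=\sup\frac{|f(X)|}{d(X)^A},\qquad \|f\|_{A,\gamma}=\|f\|_A+\sup\frac{|f(X)-f(X')|}{(d(X)+d(X'))^A|X-X'|^\gamma}.
\]
The same norms are used for functions of $\sigma_\pm$. We call $f$ \emph{admissible} if $f$ and each of its iterated derivatives along the fields $\partial_{u_a}$ and $r_\pm\partial_{r_\pm}$ has a finite norm $\|\cdot\|_{A,1/2}$. The exponent $A$ may depend on the derivative.

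\subsection{The form factors and the soft sums}

Let $\mathsf c(\square)$ and $\mathsf h(\square)$ be the content and the hook length of a box. For $\bs z=(z_+,z_-)$ put
\[
W_z(\Y)=\prod_{\square\in\Y}\frac{(z+\mathsf c(\square))^2}{\mathsf h(\square)^2},\qquad \mathcal W_{\bs z}(\Y_+,\Y_-)=\prod_\pm L^{-z_\pm^2}W_{z_\pm}(\Y_\pm).
\]

\begin{prop}\label{Pff}
Fix $B$, a compact set $\mathcal K\subset\mathbb C\setminus\Z$, a number $\eta\le\eta_0(B,\mathcal K)$ and a type. Let $X$ be a lattice configuration with $\|m_X\|\le B$ that encodes a set $I$. There is a function $\mathsf w_X(\bs z)$, independent of $\mathcal K$ and holomorphic on any given ball for large $L$, with the following properties.
\begin{itemize}
\item[i)] At a point $\hat{\bs z}=\bs z(X)+O(d/L)$ it takes the value $|(\Upsilon_I,\mathsf O_s\Omega)|^2$, provided that $\Upsilon_I\neq\Omega$.
\item[ii)] Uniformly in $X$ and in $z_\pm\in\ell_\pm+\mathcal K$,
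\begin{equation}\label{ff}
\mathsf w_X(\bs z)=L^{-n}V(\bs u)\,\mathcal W_{\bs z}(\Y_+,\Y_-)\big\{\Phi(\bs z;X)+O(d^AL^{-1/2})\big\}.
\end{equation}
Here $\Phi(\bs z;\cdot)$ does not depend on $L$ and is admissible on $\|m_X\|\le B$, uniformly in $\bs z$.
\end{itemize}
On lattice configurations that encode no set, $V\Phi=O(d^A/L)$.
\end{prop}

We need two functionals. The first is the analytic continuation of the measure $r^{w-1}\dd r/\Gamma(w)$,
\[
\rho_w[g]=g(0)+\frac1{\Gamma(w)}\int_0^\infty r^{w-1}\big(g(r)-g(0)\ee^{-r}\big)\dd r .
\]
The second is the complex average
\[
\E_z^{(M)}[f]=\frac{M!}{(z^2)_M}\sum_{|\Y|=M}W_z(\Y)f(\Y/M).
\]
We let $\rho_{\bs z}=\rho_{z_+^2}\otimes\rho_{z_-^2}$ act on $(r_+,r_-)$.

\begin{prop}\label{Psoft}
There are absolute constants $\kappa>0$ and $\tau_0\in(0,\frac1{10})$ such that the following holds for $0<\tau\le\tau_0$ and every $A$. The estimates are uniform for $z_\pm$ in a compact subset of $\{z\notin\Z:|\operatorname{Im}z|\le\tau\}$.
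\begin{itemize}
\item[i)] The limit $\E_{\bs z}=\lim_M\E^{(M)}_{z_+}\otimes\E^{(M)}_{z_-}$ exists on functions $f(\sigma_+,\sigma_-)$ with $\|f\|_{A,1/8}<\infty$. One has $\E_{\bs z}[1]=1$ and, for every $M\ge1$,
\begin{equation}\label{interp}
|\E_{\bs z}[f]|\le C\big(M^{6\tau^2}\|f\|_A+M^{-\kappa}\|f\|_{A,1/8}\big).
\end{equation}
\item[ii)] The functional $\rho_{\bs z}$ is bounded on $\frac18$-H\"older functions supported in $r_\pm\le R$. If $f(\bs w_+,\bs w_-)$ is supported in $r_\pm\le R$, then
\[
\sum_{\Y_\pm}\mathcal W_{\bs z}(\Y_+,\Y_-)\,f(\Y_+/L,\Y_-/L)=\E_{\bs z}\rho_{\bs z}[f]+O\big(L^{-\kappa}\|f\|_{A,1/4}\big).
\]
\item[iii)] One has $\sum_{|\Y_\pm|\le RL}|\mathcal W_{\bs z}|\,d^A\le CL^{6\tau^2}$.
\end{itemize}
\end{prop}

\subsection{The thermodynamic limit}

Let $\psi\in C_c^\infty(\R^2)$. By Lemma \ref{Lkin} and \eqref{size}, there is a number $B$, independent of $\eta$, such that every state or configuration with momentum and energy in $\operatorname{supp}\psi$ has $\|m\|\le B-1$. Let $\mathcal K$ contain the boundary $\mathcal R$ of a rectangle $[-R,R]+\ii[-\tau,\tau]$. Here $R\in\Z+\frac12$ exceeds $1+|F_m(\pm q)|$ for all $\|m\|\le B$.

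Take $\eta\le\eta_0$ and an even cut-off $\chi\in C_c^\infty(-2\eta,2\eta)$ equal to $1$ near $[-\eta,\eta]$. Put
\[
\chi_X=\prod_a\big(1-\chi(u_a-p_F)-\chi(u_a+p_F)\big)\prod_{\pm,i}\chi(\alpha_i^\pm)\chi(\beta_i^\pm).
\]
For an admissible $g$ supported in $\|m_X\|\le B-1$, define
\begin{equation}\label{J}
\mathcal J_{\bs n}[g]=\frac1{n_p!\,n_h!}\oint\!\!\oint\frac{\dd z_+\dd z_-}{(2\pi\ii)^2}\ \E_{\bs z}\int\dd\bs u\ \rho_{\bs z}\bigg[\frac{\chi_XV(\bs u)\,\Phi(\bs z;X)\,g(X)}{\prod_\pm(z_\pm-z_\pm(X))}\bigg].
\end{equation}
The variable $z_\pm$ runs over a loop in $(\ell_\pm+\mathcal K)\cap\{|\operatorname{Im}z|\le\tau\}$ that encloses the closure of $z_\pm(\operatorname{supp}g)$. The loop $\ell_\pm+\mathcal R$ is always allowed.

\begin{theorem}\label{Tseries}
The value of $\mathcal J_{\bs n}[g]$ does not depend on the loops. There is a constant $C_0$ such that
\begin{equation}\label{series}
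\lim_{L\to\infty}\int\psi\,\dd\mathscr S_L^{(s)}=(2\pi)^2\sum_{\bs n}\mathcal J_{\bs n}\big[\psi\big(P(m_X),E(m_X)\big)\big]-C_0\,\delta_{s,0}\,\psi(0,0).
\end{equation}
The sum has finitely many non-zero terms.
\end{theorem}

\begin{proof}
Consider the sum $\sum_X\chi_Xg(X)\mathsf w_X(\hat{\bs z})/(n_p!n_h!)$ over the lattice configurations that encode a set. Write $\mathsf w_X(\hat{\bs z})$ by Cauchy's formula on the loops and insert \eqref{ff}. Replace $\hat{\bs z}$ by $\bs z(X)$, and add the configurations that encode no set. By Proposition \ref{Psoft} iii), the total error is $O(L^{6\tau^2-1/2})$. Part ii) of that proposition evaluates the sum over $\Y_\pm$. What remains is a Riemann sum in $\bs u$ of a continuous function of compact support. Hence our sum converges to $\mathcal J_{\bs n}[g]$, whichever loops are used.

Now attach to each particle and hole of a state in \eqref{SL} the partition of unity formed by $\chi(u-p_F)$, $\chi(u+p_F)$ and their complement. This labels it as right-soft, left-soft or massive. Let $\ell_\pm$ be the net charges of the two soft groups. By \eqref{size}, $n$ and $|\ell_\pm|$ are $O(B/\eta)$, so finitely many types occur. Each labelled state corresponds to $n_p!n_h!$ lattice configurations. Its cut-off factor is $\chi_X+O(d/L)$, and its momentum and energy are those of $m_X$ up to $O(d/L)$. These errors are negligible, as above.

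For $s=0$ we have included the term $I=J_0$, which must be subtracted. It converges by \eqref{PhiF} below.
\end{proof}

The measures $\mathscr S^{(s)}_L$ are positive, so \eqref{series} implies their vague convergence.

Let $X_0$ be a threshold configuration, so that $\bs u=(u,\dots,u)$ and $r_\pm=0$. Let $\mathcal K$ also contain circles centred at $z_\pm(X_0)-\ell_\pm$. The state $\Upsilon_{n,\ell}(u)$ has $\Y_\pm=\emptyset$ and $V=L^{-n(n-1)}G(n+1)^2$. By \eqref{ff}, the holomorphic functions $L^{n^2+z_+^2+z_-^2}\mathsf w_X(\bs z)$ converge uniformly on the product of the circles, hence also inside it. Thus $\Phi(\cdot;X_0)$ extends holomorphically to this bidisc. Since $\hat{\bs z}=\bs z(X_0)+O(1/L)$,
\begin{equation}\label{PhiF}
\lim_{L\to\infty}L^{n^2+\Delta_++\Delta_-}\mathsf w_X(\hat{\bs z})=G(n+1)^2\,\Phi(\bs z(X_0);X_0).
\end{equation}
This proves that the limit \eqref{Fren} exists.

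\section{The singular behaviour of the dynamic response functions}\label{S3}

\subsection{Oscillatory integrals}

Let $Q$ be a homogeneous polynomial on a Euclidean space of dimension $D\ge0$. Put $\mathsf g=(D+\deg Q)/2$ and $C_Q=\int Q\,\ee^{-|\bs y|^2/2}\dd\bs y$. Let $\mathcal V$ range over the fields $\partial_{y_a}$ and $r_\pm\partial_{r_\pm}$.

\begin{lemma}\label{Losc}
Let $H(\bs y,r_+,r_-)$ be smooth and real. Let $f$ have compact support, and suppose that $f$ and all its iterated $\mathcal V$-derivatives are $\frac12$-H\"older. Set $\mathcal I(t)=\int\dd\bs y\,\rho_{\bs z}[Qf\ee^{-\ii tH}]$.
\begin{itemize}
\item[i)] If $\sum_{\mathcal V}(\mathcal VH)^2$ is bounded below by a positive constant on $\operatorname{supp}f$, then $\mathcal I(t)=O(|t|^{-\infty})$.
\item[ii)] Suppose that $H=H_0+O\big((|\bs y|^2+r_++r_-)^{3/2}\big)$, where $H_0=\frac b2|\bs y|^2+b_+r_++b_-r_-$ and $bb_+b_-\ne0$. If $f$ is supported close enough to $0$, then for $j=0,1$,
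\[
\partial_t^j\Big\{\mathcal I(t)-f(0)\,C_Q\,(\ii bt)^{-\mathsf g}\prod_\pm(\ii b_\pm t)^{-z_\pm^2}\Big\}=O\big(|t|^{-\mathsf g-\operatorname{Re}(z_+^2+z_-^2)-j-\frac14}\big).
\]
\end{itemize}
The constants are linear in finitely many norms of $f$. They are uniform for $H$ in a bounded subset of $C^\infty$ on which the hypotheses hold uniformly.
\end{lemma}

We apply this lemma inside \eqref{J} at fixed $\sigma_\pm$, with $H$ a linear combination of $E$ and $P$. These are smooth functions of $(\bs u,r_+,r_-)$, uniformly in $\sigma_\pm$. It remains to pass the estimates through $\E_{\bs z}$ and the loop integrals.

Let $R_t(\sigma_+,\sigma_-)$ be the quantity estimated in the lemma. By admissibility, the stated bounds hold for $\|R_t\|_A$ with a suitable $A$. Directly from the definition, $\|R_t\|_{A,1/8}=O(|t|)$. We use \eqref{interp} with $M=\lceil|t|^{\mathsf m}\rceil$.

In case i), $\mathsf m$ can be taken arbitrarily large. So the contribution to $\mathcal J_{\bs n}$ is $O(|t|^{-\infty})$.

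In case ii), the origin will be a threshold configuration $X_0$. First fix $\mathsf m$ with $\kappa\mathsf m>\mathsf g+\Delta_++\Delta_-+3$. Then take as loops two circles around $z_\pm(X_0)$ of radius at most $\tau$. Choose $\tau$ so small that $6\tau^2\mathsf m<\frac1{16}$ and $|z_+^2+z_-^2-\Delta_+-\Delta_-|<\frac1{16}$. These circles are put into $\mathcal K$ before $\eta$ is chosen, and the support of $g$ is shrunk last.

The leading term does not depend on $\sigma_\pm$, so Cauchy's formula and \eqref{PhiF} evaluate it. If $\chi_{X_0}=1$, the contribution is
\begin{equation}\label{lead}
\frac{C_Q\,\mathscr F_{n,\ell}(u)\,g(X_0)}{n!\,G(n+1)^2}(\ii bt)^{-\mathsf g}\prod_\pm(\ii b_\pm t)^{-\Delta_\pm}+O\big(|t|^{-\mathsf g-\Delta_+-\Delta_--\frac18}\big).
\end{equation}
The remainder may be differentiated once in $t$.

\subsection{Smoothness away from the thresholds}

Take a unit vector $(x_0,t_0)$ and $H=t_0E-x_0P$. Then
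\[
\partial_{u_a}H=e_a\big(t_0\en'(u_a)-x_0\big),\qquad r_\pm\partial_{r_\pm}H=\pm r_\pm(t_0v_\pm-x_0).
\]
Here $v_\pm$ is a convex combination of values of $\en'$ on $[\pm p_F-2\eta,\pm p_F+2\eta]$. Since $\en'$ is strictly increasing, all these derivatives vanish in two cases only.
\begin{itemize}
\item[1)] One has $r_+=r_-=0$, and all $u_a$ solve $t_0\en'(u)=x_0$. Then $X$ is a threshold configuration, and $(P,E)\in\Sigma$.
\item[2)] One has $x_0=t_0v_\pm$ and $r_\mp=0$, and all $u_a$ lie within $2\eta$ of $\pm p_F$. By \eqref{size}, $(P,E)$ is then within $CB\eta$ of a sonic line.
\end{itemize}
This discussion involves only finitely many bounded parameters: $\bs u$, $r_\pm$, $v_\pm$, the two soft energies and $(x_0,t_0)$. It extends to the closure of their range. By compactness, $\sum(\mathcal VH)^2$ is bounded below away from the two cases, uniformly in $\sigma_\pm$ and $(x_0,t_0)$.

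Suppose that $\operatorname{supp}\psi\cap\Sigma=\emptyset$. For small $\eta$, neither case occurs on the support of $\psi(P,E)$. By \eqref{series} and Lemma \ref{Losc} i), the Fourier transform of $\psi\mathscr S^{(s)}$ decays rapidly. Hence $\mathscr S^{(s)}$ has a $C^\infty$ density on $\R^2\setminus\Sigma$.

\subsection{The large-distance and long-time behaviour}

In the setting of Theorem \ref{T3}, choose $\eta$ so small that case 2) is impossible and $||u|-p_F|>2\eta$. A smooth partition of unity in $(\bs u,r_+,r_-)$ isolates the threshold configurations, and the rest is $O(T^{-\infty})$. Near each of them put $u_a=u+y_a$. Lemma \ref{Losc} ii) applies with
\[
Q=V,\qquad \mathsf g=n^2/2,\qquad b=et_0\en''(u),\qquad b_\pm=v_Ft_0\mp x_0 .
\]
The constant $b$ is irrelevant when $n=0$. The Gaudin--Mehta integral gives $C_Q=(2\pi)^{n/2}n!\,G(n+1)$. Theorem \ref{T3} now follows from \eqref{lead}. \qed

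\subsection{The edge singular behaviour}

Two threshold curves that share an arc have the same slope there, hence the same $u$, and then the same $n$ and $\ell$. The arcs are analytic and none is straight. So each curve meets the other curves and the sonic lines in a countable set.

Let $(k,\omega_0)$ be as in Theorem \ref{T2}, with configuration $X_0$. Take $\psi$ equal to $1$ near this point, with small support. For small $\eta$, the only stationary configuration in the support is the threshold configuration of type $(n,\ell)$, with momentum close to $u$. Hence, up to a smooth function, $\psi\mathscr S^{(s)}$ comes from a small neighbourhood of $X_0$.

In this neighbourhood we use the total momentum $k'$ as a coordinate:
\[
u_a=u+y_a+\frac en(k'-k-r_++r_-),\qquad \sum_ay_a=0,\qquad \dd\bs u=\dd k'\,\delta\Big(\sum_ay_a\Big)\dd^ny .
\]
This substitution preserves admissibility. It writes the localised term as an integral over $k'$ of distributions in $\omega$ that depend continuously on $k'$. Off the curve, these distributions are therefore the restrictions of its smooth density.

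At $k'=k$ the phase $H=E-\omega_0$ satisfies the hypothesis of Lemma \ref{Losc} ii), with $b=e\en''(u)$ and $b_\pm=v_F\mp v$. Now $\mathsf g=(n^2-1)/2$. Since $V$ is translation invariant, $C_Q=(2\pi)^{(n-1)/2}n!\,G(n+1)/\sqrt n$. By \eqref{lead},
\begin{equation}\label{FT}
\int\ee^{-\ii t\delta}(\psi\mathscr S^{(s)})(k,\omega_0+\delta)\,\dd\delta=\mathcal A\,(\ii t)^{-\nu_+}(-\ii t)^{-\nu_-}+R(t),\qquad |R|+|tR'|=O\big(|t|^{-\vartheta-1-\frac18}\big).
\end{equation}

For $t\ne0$, the transform of $\Xi(\pm\delta)|\delta|^\vartheta$ is $\Gamma(\vartheta+1)(\pm\ii t)^{-\vartheta-1}$. Since $\nu_++\nu_-=\vartheta+1$, the reflection formula shows that the first term of \eqref{FT} is the transform of the singular term of \eqref{edge}. The range $|t|\le1$ contributes a smooth function of $\delta$.

Finally, pick a non-integer $\beta\in(\vartheta+\frac1{10},\vartheta+\frac18)$. In the inverse transform of $R$, expand $\ee^{\ii t\delta}$ to order $\lfloor\beta\rfloor$ for $|t|<1/|\delta|$, and integrate by parts for $|t|>1/|\delta|$. This gives a polynomial plus $O(|\delta|^\beta)$, and proves \eqref{edge}.

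\subsection{The non-vanishing of the amplitudes}

We use the notation $f$, $\varrho_j$, $\bb$ and $K_s$ of Appendix \ref{AA}. Suppose that $F_m$ takes no integer value on $[-q,q]$. Appendix \ref{AC} then shows that $\mathscr F_{n,\ell}(u)$ is a non-zero multiple of $\lim_L\mathcal D^2$, where
\begin{equation}\label{calD}
\mathcal D=\det\big[\delta_{jl}+2\pi\varrho_jK_s(\lambda_j-\lambda_l)/\bb(\lambda_j)\big].
\end{equation}

\emph{Proof of Theorem \ref{T2} a).} For $y>q$ let $\mathfrak h_y=\big(\int_q^yK(\cdot-y')\dd y'\big)^{\rm dr}$. Since $(1-\mathsf K1)^{\rm dr}=1$, one has $\mathfrak h_\infty(x)+\mathfrak h_\infty(-x)=1$. Hence $0<\mathfrak h_y<\mathfrak h_\infty<1$. Also $\mathfrak h_y(-q)\le\mathfrak h_y(q)$ by \eqref{plane}.

With $y=p^{-1}(u)$ one has $F_m=s\mathfrak h_\infty-\mathfrak h_y$. If $s=0$, then $\Delta_+=(1-\mathfrak h_y(q))^2$ and $\Delta_-=\mathfrak h_y(-q)^2$. If $s=1$, then $\Delta_\pm=F_m(\pm q)^2$, with $F_m>0$ and $F_m(q)+F_m(-q)<1$. In both cases $\Delta_\pm>0$ and $\Delta_++\Delta_-<1$. As $\nu_\pm=\Delta_\mp$, the claims on the exponents follow.

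The function $F_m$ takes values in $(-1,0)$ if $s=0$ and in $(0,1)$ if $s=1$. So the two sets of roots interlace for large $L$, and all $\varrho_j$ are negative. The matrix $\mathsf T_{jl}=-2\pi\varrho_lK(\lambda_j-\lambda_l)/\bb(\lambda_j)$ has positive entries by \eqref{bid}. Its eigenvalues $t_i$ are non-negative because $K$ is positive definite. Their sum is at most $K(0)/K(2q)$.

If $s=1$, the row sums are $1-2c/\bb(\lambda_j)$. Since $\bb$ is bounded by \eqref{sigma}, the $t_i$ stay away from $1$. Hence $\mathcal D=\prod(1-t_i)$ is bounded below.

If $s=0$, then $\mathsf T$ is stochastic, with left eigenvector $(\varrho_j\bb(\lambda_j))_j$. By Doeblin's bound, its eigenvalues other than $t_1=1$ are at most $1-K(2q)/K(0)$. A rank one expansion gives
\[
|\mathcal D|=\frac{K(0)\big(\sum_j\varrho_j\big)^2}{\sum_{j,l}\varrho_j\varrho_lK(\lambda_j-\lambda_l)}\prod_{i\ge2}(1-t_i),
\]
which is again bounded below. \qed

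\emph{Proof of Theorem \ref{T2} b).} The quantities $q$, $p$ and $F_m$ are analytic in $c$. At $r_\pm=0$, every factor of $\Phi$ constructed in Appendix \ref{AC} is holomorphic in $(c,u)$ near a real point. By \eqref{PhiF} and Cauchy's formula, $\mathscr F_{n,\ell}$ is real analytic in $(c,u)$.

Fix $u$ with $k=k_{n,\ell}(u)\ne0$, and a circle enclosing all the roots. By \eqref{sigma}, the limit of $f$ is bounded on this circle uniformly for large $c$. On bounded sets, $2\pi K=\frac2c+O(c^{-3})$. Write the sum in \eqref{bid} as an integral over the circle. Inside the circle, $\bb$ then equals $2c$, $2k/c$ or $-2/c$ for $s=1$, $0$ or $-1$, up to a factor $1+O(c^{-2})$. In particular $F_m$ avoids the integers.

Now $\mathcal D$ is the Fredholm determinant on the circle with kernel $-\ii f(w)K_s(w-w')/\bb(w)$, which is $O(c^{-2})$. Thus $\mathscr F_{n,\ell}(u)>0$ for large $c$, hence for all $c$ outside a discrete set. We take one such $u$ on each of the three arcs of each curve and use analyticity in $u$. \qed

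For $c$ as in b), the points of Theorem \ref{T2} with $\mathcal A>0$ are dense in $\Sigma$. At these points the transform \eqref{FT}, which is valid for every $\vartheta$, does not decay rapidly. So they belong to the singular support. This completes the proof of Theorem \ref{T1}. \qed

\section{Conclusion}

We have constructed the DRFs of an interacting Bethe Ansatz solvable model from its finite volume eigenstates, and shown that they have the singularity structure proposed in \cite{IG,KKMST12,K18b}.

Two limitations remain. We do not describe the local behaviour on the sonic lines, where infinitely many thresholds accumulate. We also do not treat the XXZ chain. That would require a classification of its complex Bethe roots at finite excitation energy. It would also require estimates uniform in the Umklapp integer, since momentum on a lattice is only defined modulo $2\pi$.

\appendix

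\section{Auxiliary theorems}\label{AA}

\subsection{Bethe states and form factors}

The equations \eqref{BAE} have a unique real solution, and $J_0$ gives the ground state \cite{LL,YY}. The Bethe states form an orthogonal basis \cite{Do}. Their momentum is $\sum\mu_\sn$ and their energy is $\sum\mu_\sn^2$.

For two sets of roots $\lambda$ and $\mu$ of cardinalities $N$ and $N+s$, put
\[
f(w)=\frac{\prod(w-\mu_\sn)}{\prod(w-\lambda_j)},\qquad \varrho_j=\operatorname{Res}_{\lambda_j}f,\qquad \bb(x)=\frac{f(x+\ii c)-f(x-\ii c)}\ii .
\]
Since $f(x-\ii c)=\ee^{2\pi\ii F(x)}f(x+\ii c)$, one has $\bb=-2f(\cdot+\ii c)\ee^{\ii\pi F}\sin\pi F$. Summing the residues of $f(w)K(w-x)$ gives
\begin{equation}\label{bid}
\bb(x)+2\pi\sum_j\varrho_jK(\lambda_j-x)=2c\,\delta_{s,1}.
\end{equation}
Let $\mathsf V$ denote the Vandermonde product, and set
\[
\mathsf C(\lambda,\mu)=\frac{\mathsf V(\lambda)\mathsf V(\mu)}{\prod(\lambda_j-\mu_\sn)},\qquad \Pi(\lambda,\mu)=\prod|\lambda_j-\mu_\sn+\ii c|,\qquad \mathsf A_{jl}=\delta_{jl}\bb(\lambda_j)+2\pi\varrho_jK(\lambda_j-\lambda_l).
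\]
Put $\mathsf A'_{jl}=\mathsf A_{jl}-2\pi\varrho_jK(\lambda_*-\lambda_l)$, where $\lambda_*$ is the largest $\lambda_j$. Let $\mathcal G_\mu=\det 2\pi[\delta_{\sn\sn'}\xi'(\mu_\sn)-K(\mu_\sn-\mu_{\sn'})]$ be the Gaudin determinant.

We use the norm formula \cite{Kor}, Slavnov's formula for the density \cite{Sl}, and the formula for the field in \cite[(38)--(41)]{CCS}. For $s\le0$ and any two eigenstates without a common root, they give the squared normalised matrix element of $\mathsf O_s$ as
\begin{equation}\label{exact}
\frac{\Pi(\lambda,\lambda)}{\Pi(\mu,\mu)}\,\frac{\mathsf C(\lambda,\mu)^2\,T_s^2}{\mathcal G_\lambda\mathcal G_\mu},\qquad T_0=\frac{\sum\mu_\sn-\sum\lambda_j}{\bb(\lambda_*)}\det\mathsf A',\qquad T_{-1}=\frac{\det_{N-1}\mathsf A'}{\sqrt c}.
\end{equation}
In $T_{-1}$ the row and the column of $\lambda_*$ are omitted.

\begin{lemma}\label{Lexact}
Put $K_1=K$ and $C_1=c$. For $s\le0$ put $K_s=K-K(0)$ and $C_s=c^{s+2}/4$. For all three values of $s$ and $\Upsilon_I\ne\Omega$, formula \eqref{exact} holds with $T_s^2=C_s\mathcal D^2\prod_j\bb(\lambda_j)^2$, where $\mathcal D$ is given by \eqref{calD}. If $\lambda_j=\mu_\sn$, the factor $\lambda_j-\mu_\sn$ is cancelled against $\sin\pi F(\lambda_j)=\pm\sin\pi(\xi(\lambda_j)-\xi(\mu_\sn))$.
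\end{lemma}

\begin{proof}
Let $s\le0$. By \eqref{bid}, $\mathsf A\varrho=0$ and $\mathbf 1^{t}\mathsf A=0$. So the adjugate of $\mathsf A$ is $\mathsf t\,\varrho\mathbf 1^t$ for a scalar $\mathsf t=\mathsf t(\lambda,\mu)$. The sum $\sum\varrho_j$ equals $1$ if $s=-1$, and $\sum\lambda_j-\sum\mu_\sn$ if $s=0$. Rank one expansions give
\[
T_s=\pm c^{s/2}\mathsf t\Big(\sum\varrho_j\Big)^2,\qquad \det\big(\mathsf A-\tfrac2c\varrho\mathbf 1^t\big)=-\tfrac2c\,\mathsf t\Big(\sum\varrho_j\Big)^2 .
\]
This is the claim, since $2\pi K(0)=2/c$.

The density is self-adjoint. So for $s=0$, the rational function $\Pi(\lambda,\lambda)^2\mathsf t(\lambda,\mu)^2$ is symmetric on pairs of Bethe states. As $L$ varies these pairs are dense, so the symmetry is an identity. Now let $s=1$, apply the identity to $(\lambda\cup\{x\},\mu)$ and let $x\to\infty$. One has
\[
\Pi(\lambda\cup x,\lambda\cup x)\sim cx^{2N}\Pi(\lambda,\lambda),\quad \mathsf t(\lambda\cup x,\mu)\sim\pm x^{-N-1}\det\mathsf A,\quad \mathsf t(\mu,\lambda\cup x)\sim\pm x^{N-1}\mathsf t(\mu,\lambda).
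\]
Thus $\Pi(\mu,\mu)\mathsf t(\mu,\lambda)=\pm c\,\Pi(\lambda,\lambda)\det\mathsf A$. The case $s=1$ follows from the case $s=-1$ by conjugation.

For common roots, write $\mathsf CT_s$ as a constant times $\mathsf V(\mu)\mathsf V(\lambda)^{-1}\det[\delta_{jl}\bb(\lambda_j)/\varrho_j+2\pi K_s(\lambda_j-\lambda_l)]$. At fixed quantum numbers the roots are analytic in $L$, and both sides of the formula are continuous in $L$. As $L\to\infty$, $F(\lambda_j)\to s/2$; for $s=0$ one has $F(\lambda_j)=-k_{\Upsilon_I}K(0)+O(L^{-3})$. So common roots occur only for isolated $L$, unless $s=k_{\Upsilon_I}=0$. In that case the matrix element vanishes by conservation of the particle number. The determinant also vanishes, because $\varrho\neq0$ is a null vector.
\end{proof}

\subsection{The $z$-measures}

Let $W_{z,z'}(\Y)=\prod_\square(z+\mathsf c)(z'+\mathsf c)/\mathsf h^2$ and $\mathfrak M^{(M)}_{z,z'}=M!\,W_{z,z'}/(zz')_M$. We use three facts from \cite{KOV,BO}. The identities in them are rational, so they hold for complex parameters.
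\begin{itemize}
\item[Z1)] The weights $\mathfrak M^{(M)}_{z,z'}$ sum to $1$ over $|\Y|=M$. If a diagram with these weights is given a uniform standard tableau, then the shape occupied by $1,\dots,M'$ has weights $\mathfrak M^{(M')}_{z,z'}$.
\item[Z2)] For $z'=\bar z$ these shapes form a Markov chain. At size $M$, a box is added with probability $|z+\mathsf c|^2/(|z|^2+M)$ times its Plancherel transition probability.
\item[Z3)] One has $\dim\Y/|\Y|!=\det[(a_i+b_j)^{-1}]/\prod_i\Gamma(a_i+\frac12)\Gamma(b_i+\frac12)$, and
\[
W_z(\Y)=\Big(\frac{\dim\Y}{|\Y|!}\prod_i\frac{\sin\pi z}\pi\,\Gamma(a_i+z+\tfrac12)\,\Gamma(b_i-z+\tfrac12)\Big)^2 .
\]
\end{itemize}

\section{Observables in the large volume limit}\label{AB}

This appendix proves Lemma \ref{Lkin}.

\subsection{The velocity of the excitations}

We use the method of moving planes in integral form, as in \cite{CLO}. Let $g=g_0^{\rm dr}$ with $g_0$ increasing on $[-q,q]$, and let $0\le b<q$. We claim that
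\begin{equation}\label{plane}
g\le0\ \text{ on }[-q,2b-q)\quad\Longrightarrow\quad g(x)-g(2b-x)\ge g_0(x)-g_0(2b-x)\ \text{ on }(b,q].
\end{equation}
Put $\bar g=g\mathbf 1_{[-q,q]}$ and $\mathsf d(x)=\bar g(x)-\bar g(2b-x)$. For $x\in(b,q]$,
\[
\mathsf d(x)=g_0(x)-g_0(2b-x)+\int_b^\infty\big[K(x-y)-K(x+y-2b)\big]\mathsf d(y)\,\dd y .
\]
The kernel is positive and has norm less than $1$ on $(b,q]$. By hypothesis $\mathsf d\ge0$ on $(q,\infty)$. The Neumann series gives \eqref{plane}.

Since $\varepsilon(\pm q)=0$, one has $\varepsilon'=(2x)^{\rm dr}$. This function is odd, and it is positive on $(0,q]$ by \eqref{plane} with $b=0$. Let $v=\varepsilon'/Z$, fix $x_0>0$ and put $g=\varepsilon'-v(x_0)Z=(2x-v(x_0))^{\rm dr}$. Then $g(x_0)=0$ and $g'(x_0)=Z(x_0)v'(x_0)$.

If $x_0<q$, then $g<0$ on $[-q,0]$. Let $x_1\in(0,x_0]$ be the first zero of $g$. If $x_1<x_0$, then \eqref{plane} with $b=(x_0+x_1)/2$ gives $g(x_0)>0$, which is false. So $g\le0$ on $[-q,x_0]$, and \eqref{plane} with $b=x_0$ gives $g'(x_0)\ge2$.

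If $x_0\ge q$ and $v(x_0)\ge v(q)$, then $g\le0$ on $[-q,q]$. Hence $g'(x_0)=2+\int_{-q}^qK'(x_0-y)g(y)\dd y\ge2$. The inequality $v\ge v(q)$ therefore persists on $[q,\infty)$. Thus $v'\ge2/Z$ on $\R$, and $\en''\ge2/\sup Z^2$. This proves i).

\subsection{The counting function}

Assume $\|m_I\|\le B$. Let $x_\sn=\xi^{-1}(\sn)$ for $\sn\in\Lambda$, and $q_\pm=\xi^{-1}(\pm N/2)$. On $\R$ one has $L\le\xi'\le CL$ and $|\xi-Lx|\le CL$. So for $g\in C^1$,
\[
\sum_{\sn\in I}g(\mu_\sn)=\sum_{j\in J_0}g(x_j)+O(1)=\int_{q_-}^{q_+}g\,\xi'+O(1).
\]
The choice $g=K(x-\cdot)$ shows that $\xi'/L$ solves the equation for $Z$ on $[q_-,q_+]$, up to $O(1/L)$. Its integral over this interval is $2p_F$. The integral of the exact solution increases with the length of the interval, at a rate at least $1$. Hence $q_+-q_-=2q+O(1/L)$.

Summing \eqref{BAE} gives $k_{\Upsilon_I}=P(m_I)+O(1/L)$, which is bounded. The choice $g(x)=x$ then gives $q_++q_-=O(1/L)$. Therefore $\xi=Lp+O(1)$, and the integral equation extends this to the strip.

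The same holds for $\xi_0$. So $F=O(1)$ and $x_j-\lambda_j=-F(\lambda_j)/(LZ(\lambda_j))+O(L^{-2})$. Let $\varsigma=\sum\delta_{\mu_\sn}-\sum\delta_{\lambda_j}$. For $g$ bounded and holomorphic near an interval containing the roots, we obtain
\begin{equation}\label{sigma}
\int g\,\dd\varsigma=\int g\circ p^{-1}\dd m_I-\int_{-q}^qg'F+O(L^{-1}).
\end{equation}
For $g=\theta(x-\cdot)$ this is the integral equation for $F_{m_I}$, so $F=F_{m_I}+O(1/L)$. Finally $x^2-h=\varepsilon-\mathsf K\varepsilon$ and $\int\mathsf K\varepsilon\,\dd\varsigma=-\int_{-q}^q\varepsilon'F$. Hence $\omega_{\Upsilon_I}=E(m_I)+O(1/L)$. This proves iii).

\subsection{States of bounded energy}

For an arbitrary state let $J'=\{\sn\in\Lambda:|x_\sn|\le q\}$. From $x^2-h=\varepsilon-\mathsf K\varepsilon$ and the sign of $\varepsilon$,
\[
\sum_{\sn\in I}(\mu_\sn^2-h)-L\int_{-q}^q\varepsilon=\sum_{\sn\in I}\varepsilon(x_\sn)-\int_{-q}^q\varepsilon\,\xi'=\sum_{\sn\in I\triangle J'}|\varepsilon(x_\sn)|+O(1).
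\]
By iii), the right side is bounded for $\Omega$. It is therefore bounded whenever $\omega_{\Upsilon_I}$ is. By i), the distances from the points of $I\triangle J'$ to the nearest end of $J'$ then sum to $O(L)$. In particular there are $O(\sqrt L)$ such points.

Move each end of $J'$ by the net charge of the points nearest to it. This gives an interval $J''$ with $N+s$ sites, for which the sum of distances is still $O(L)$. Now each of the two groups is neutral, so $\|m_I-m_{J''}\|=O(1)$. Since the momentum is bounded, the centre of $J''$ is $O(1)$. Hence $\|m_{J''}\|=O(1)$, which proves ii). \qed

\section{Asymptotics of the form factors}\label{AC}

This appendix proves Proposition \ref{Pff}.

\subsection{The complex deformation}

By Lemma \ref{Lkin}, the functions $\mathsf x=(\xi_0/L)^{-1}$ and $\vp(u)=-F(\xi^{-1}(Lu))$ are holomorphic and bounded on a fixed neighbourhood $U$ of an interval containing all momenta. Put $y(t)=t+\vp(t/L)$ and $t_j=y^{-1}(j)$. Then
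\[
\lambda_j=\mathsf x(j/L),\qquad \mu_\sn=\mathsf x(y(\sn)/L),\qquad F(\lambda_j)=t_j-j .
\]
Changing variables in Lemma \ref{Lexact} gives
\begin{equation}\label{fact}
|(\Upsilon_I,\mathsf O_s\Omega)|^2=\mathcal N\,L^{-s^2}D(I)^2\,\mathcal D^2,\qquad D(I)=\mathsf C(J_0,y(I))\prod_{j\in J_0}\frac{\sin\pi(t_j-j)}\pi .
\end{equation}
The prefactor is
\[
\mathcal N=\frac{C_s\prod_{\sn\in I}y'(\sn)}{(2\pi)^s\,\widehat{\mathcal G}_\lambda\widehat{\mathcal G}_\mu}\exp\Big(-\iint\log\Big|(x-x'+\ii c)\frac{\xi_0(x)-\xi_0(x')}{L(x-x')}\Big|\,\dd\varsigma\,\dd\varsigma\Big),
\]
where $\widehat{\mathcal G}_\mu=\mathcal G_\mu/\prod2\pi\xi'(\mu_\sn)$. The Fredholm series shows that $\widehat{\mathcal G}_\mu=\det(1-\mathsf K)+O(1/L)$, and likewise for $\lambda$. The weights in \eqref{calD} are
\begin{equation}\label{nu}
\frac{2\pi\varrho_j}{\bb(\lambda_j)}=\frac{\varpi(j/L)\operatorname{Res}_{j/L}\tilde f}{\sin\pi(t_j-j)},\qquad \tilde f(u)=\frac{\prod_{I}(u-y(\sn)/L)}{\prod_{J_0}(u-j/L)},\qquad \varpi=\frac{-\pi\,\mathsf x'f(\mathsf x)}{\tilde f\,f(\mathsf x+\ii c)\,\ee^{\ii\pi F(\mathsf x)}} .
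\end{equation}
The ratio $f(\mathsf x)/\tilde f$ is the exponential of the $\varsigma$-integral of a holomorphic function. So \eqref{sigma} applies to $\mathcal N$ and $\varpi$. Up to factors $1+O(d/L)$, they are exponentials of $L$-independent continuous polynomials of degree at most two in $m_X$.

Set $\hat z_\pm=\ell_\pm\pm\vp(\pm p_F)$. Given $\bs z$, add to $\vp$ the affine function that makes $\ell_\pm\pm\vp(\pm p_F)=z_\pm$. Define $\mathsf w_X(\bs z)$ by \eqref{fact} and \eqref{nu} with this new $\vp$, leaving $\mathcal N$, $\varpi$ and the $\lambda_j$ unchanged. This gives i).

To see that $\mathsf w_X$ is holomorphic, multiply row $j$ of $\mathcal D$ by the factor $\sin\pi(t_j-j)/\prod_\sn(j-y(\sn))$ of $D(I)$. Whenever $y(\sn)=j$, both the sine and $\operatorname{Res}_{j/L}\tilde f$ vanish. So the new entries are holomorphic.

From now on $\vp$ is the deformed function. It is within $O(d/L)$ of the function $\vp_X$, defined as $-F_{m_X}\circ p^{-1}$ with the corresponding affine correction. It is bounded on $U$ in terms of $B$ and $\mathcal K$ only. Choose $\eta_0$ so small that $U$ contains the $5\eta_0$-neighbourhood of $[-p_F,p_F]$, and that
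\begin{equation}\label{eta}
|\vp(u)-\vp(\pm p_F)|\le\tfrac12\operatorname{dist}(\mathcal K,\Z)\qquad\text{for }|u\mp p_F|\le5\eta_0 .
\end{equation}
We write $\zeta_\pm=\ell_\pm\pm\vp$ and $\bar\ell=\ell_++\ell_-$. With the divided difference $\vp[u,u']$, we put
\[
\mathsf y(t,t')=\frac{y(t)-y(t')}{t-t'}=1+\frac1L\vp[t/L,t'/L].
\]

\subsection{The filled interval}

Put $x_j^\pm=N/2\mp j$. Write $j-y(\sn)=(t_j-\sn)\mathsf y(t_j,\sn)$ and use the reflection formula. This gives the exact expression
\[
D(J)=\pm\frac{G(N+\bar\ell+1)}{G(N+1)}\cdot\prod_{\pm,\ j\in J_0}\frac{\Gamma(x_j^\pm+\frac12)}{\Gamma(x_j^\pm+\frac12+\zeta_\pm(t_j/L))}\cdot\frac{\prod_{\sn<\sn'\in J}\mathsf y(\sn,\sn')}{\prod_{j\in J_0,\,\sn\in J}\mathsf y(t_j,\sn)} .
\]
We use Stirling's formula and the midpoint rule in the forms
\begin{gather*}
\log\frac{\Gamma(x+\frac12+\zeta)}{\Gamma(x+\frac12)}=\zeta\log x+\frac{\zeta^2}{2x}+O(x^{-2}),\\
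\sum_{j\in J_0}g(\tfrac jL)\log(p_F\mp\tfrac jL)=L\int_{-p_F}^{p_F}g(u)\log(p_F\mp u)\dd u+\frac{\log2}2g(\pm p_F)+O\Big(\frac{\log L}L\Big).
\end{gather*}
The first remainder is holomorphic in $\zeta$ in the relevant range, by \eqref{eta}. In its sum over $j$ one may replace $\zeta_\pm$ by $z_\pm$, at a cost $O(L^{-1}\log L)$.

Let $\Theta=\int_{-p_F}^{p_F}\vp(u)\log\frac{p_F+u}{p_F-u}\dd u=\frac12\iint\vp[u,u']\dd u\,\dd u'$. The logarithms of the three factors are then
\[
\bar\ell(N\log N-N)+\tfrac{\bar\ell^2}2\log L,\qquad -\bar\ell(N\log N-N)+L\Theta-\tfrac{z_+^2+z_-^2}2\log L,\qquad -L\Theta ,
\]
up to $O(L^{-1}\log L)$ and $L$-independent locally holomorphic functionals of $\vp$. The extensive terms cancel, so that
\begin{equation}\label{DJ}
D(J)^2=L^{\bar\ell^2-z_+^2-z_-^2}\,\mathcal Q(\vp)\big(1+O(L^{-1}\log L)\big),
\end{equation}
where $\mathcal Q$ is holomorphic and non-zero.

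\subsection{The particles and the holes}

Let $e_\sn=1$ on $I\setminus J$ and $e_\sn=-1$ on $J\setminus I$. Then
\begin{equation}\label{ratio}
\frac{D(I)}{D(J)}=\pm\prod_{\sn<\sn'\in I\triangle J}\big(y(\sn)-y(\sn')\big)^{e_\sn e_{\sn'}}\prod_{\sn\in I\triangle J}\mathfrak g(\sn)^{e_\sn},\qquad \mathfrak g(t)=\frac{\prod_{\sn\in J}(y(t)-y(\sn))}{\prod_{j\in J_0}(y(t)-j)} .
\end{equation}
At a hole the vanishing factor of $\mathfrak g$ is omitted. Put $u=t/L$ and $\varkappa(u)=\int_{-p_F}^{p_F}\vp[u,u']\dd u'$. Then
\begin{equation}\label{g}
\mathfrak g(t)=\ee^{\varkappa(u)+O(1/L)}\,\frac{\Gamma(t+\frac{N+1}2+\ell_-)\,\Gamma(y(t)-\frac{N-1}2)}{\Gamma(t-\frac{N-1}2-\ell_+)\,\Gamma(y(t)+\frac{N+1}2)} .
\end{equation}
The following evaluations hold up to signs and factors $1+O(1/L)$.

A massive particle contributes $L^{\bar\ell}\ee^{\varkappa}|u+p_F|^{\zeta_-}|u-p_F|^{\zeta_+}$. A massive hole contributes the inverse of this expression times $\pi^{-1}\sin\pi\vp(u)$.

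For the right soft modes put $\mathfrak u(u)=\ee^{\varkappa}(u+p_F)^{\zeta_-}|u-p_F|^{\zeta_+-z_+}$. By \eqref{eta},
\[
\Gamma(a+\tfrac12+\zeta_+)=\Gamma(a+\tfrac12+z_+)\,a^{\zeta_+-z_+}\big(1+O(|\zeta_+-z_+|/a)\big).
\]
At Frobenius coordinate $a$ one has $|\zeta_+-z_+|\le Ca/L$. So a particle with coordinate $a$ and a hole with coordinate $b$ contribute, respectively,
\[
L^{\bar\ell-z_+}\mathfrak u(u)\,\frac{\Gamma(a+z_++\frac12)}{\Gamma(a+\frac12)}\qquad\text{and}\qquad \frac{L^{z_+-\bar\ell}}{\mathfrak u(u)}\,\frac{\sin\pi\zeta_+(u)}\pi\,\frac{\Gamma(b-z_++\frac12)}{\Gamma(b+\frac12)} .
\]
The mutual factors of these modes give $\det[(a_i+b_j)^{-1}]$, up to a factor $1+O(d^2/L)$. There are as many particles as holes. By Z3), the square of their total contribution is
\begin{equation}\label{soft}
W_{z_+}(\Y_+)\prod_i\Big(\frac{\mathfrak u(p_F+\alpha_i^+)}{\mathfrak u(p_F-\beta_i^+)}\,\frac{\sin\pi\zeta_+(p_F-\beta_i^+)}{\sin\pi z_+}\Big)^2\big(1+O(d^2L^{-1}\log L)\big).
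\end{equation}
The left soft modes are treated by reflection.

Each soft group is neutral, so its mutual factors with the other modes carry no power of $L$. Up to $O(d^A/L)$ they equal the same products evaluated at the points of $m_X$. Their denominators stay away from $0$. Their numerators are $O(1/L)$ when a massive site coincides with a soft one, which gives the last assertion of the proposition.

The squared mutual factors of the massive modes give $L^{(s-\bar\ell)^2-n}V(\bs u)\prod_{e_a>e_b}(u_a-u_b)^{-2}$. Together with \eqref{fact} and \eqref{DJ}, the total exponent of $L$ is
\[
-s^2+\big(\bar\ell^2-z_+^2-z_-^2\big)+2\bar\ell(s-\bar\ell)+(s-\bar\ell)^2-n=-n-z_+^2-z_-^2,
\]
as required in \eqref{ff}.

\subsection{The determinant}

Put $\tilde y(u)=y(Lu)/L$ and fix $\sn_0\in\Lambda$. Define
\[
\mathfrak f=\tilde y'\cdot(\varpi\tilde f)\circ\tilde y,\qquad \mathfrak r(u)=\mathfrak f(u)\,\frac{\sin\pi(y(Lu)-\sn_0)}{\sin\pi(Lu-\sn_0)} .
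\]
By \eqref{nu}, $\mathcal D$ is the Fredholm series
\[
\mathcal D=\sum_l\frac1{l!}\,\mathcal L^{\otimes l}\Big[\det_{l\times l}K_s\big(\mathsf x(\tilde y(v_i))-\mathsf x(\tilde y(v_{i'}))\big)\Big],\qquad \mathcal L[g]=-\sum_j\operatorname{Res}_{t_j/L}\frac{g\,\mathfrak f}{\sin\pi\vp}.
\]

Take $\delta\in(\eta,2\eta)$ and $\delta'\in(3\eta,4\eta)$. Let $\Gamma_1$ and $\Gamma_2$ be the boundaries of the rectangles centred at $0$, of half-height $\delta$ and half-widths $p_F+4\eta$ and $p_F-\delta'$. Choose $\delta$ and $\delta'$ so that these contours avoid the zeros of $\sin\pi\vp$ and the massive holes. By compactness, finitely many choices suffice for all $\vp$ and $\bs u$, with uniform margins. By \eqref{eta}, every zero of $\sin\pi\vp$ inside $\Gamma_1$ lies inside $\Gamma_2$.

Inside $\Gamma_2$ the only poles of $\mathfrak r$ are massive holes, and
\[
\frac{\mathfrak f}{\sin\pi\vp}=\mathfrak r\,\big[\cot\pi\vp-\cot\pi(y(Lu)-\sn_0)\big].
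\]
For generic $\bs z$, the functions $\mathfrak f/\sin\pi\vp$ and $\mathfrak r\cot\pi\vp$ thus have the same residues at the zeros of $\sin\pi\vp$. The residue theorem gives
\begin{equation}\label{Lfun}
\mathcal L[g]=-\oint_{\Gamma_1}\frac{g\,\mathfrak f}{\sin\pi\vp}\frac{\dd u}{2\pi\ii}+\oint_{\Gamma_2}g\,\mathfrak r\cot\pi\vp\,\frac{\dd u}{2\pi\ii}-\sum_{a}g(u_a)\cot\pi\vp(u_a)\operatorname{Res}_{u_a}\mathfrak r .
\end{equation}
Here and below, $a$ runs over the holes inside $\Gamma_2$. Write $\mathfrak r=\mathfrak r_0/\prod_a(u-u_a)$.

By \eqref{g} and Stirling's formula, on $\Gamma_1$ one has
\[
\mathfrak f=\varpi\,\ee^\varkappa(u+p_F)^{\zeta_-}(u-p_F)^{\zeta_+}\prod_{\sn\in I\triangle J}(u-\sn/L)^{e_\sn}\big(1+O(d/L)\big).
\]
On and inside $\Gamma_2$ the same formula holds for $\mathfrak r$, with $(-1)^{\ell_+}(p_F-u)^{\zeta_+}$ in place of $(u-p_F)^{\zeta_+}$. So $\mathfrak f$ and $\mathfrak r_0$ are bounded there, and they are within $O(d^A/L)$ of $L$-independent functions of $X$.

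Now regard $\mathfrak f$, $\mathfrak r_0$, $\vp$, the kernel and the $u_a$ as independent variables. We claim that $\mathcal D\prod_a\sin\pi\vp(u_a)$ is holomorphic in them, and bounded when $\mathfrak f$ and $\mathfrak r_0$ are bounded.

Insert \eqref{Lfun} in the Fredholm series, which converges by Hadamard's inequality. Each hole occurs at most once in a non-zero term, so the sines cancel the poles of the cotangents. A term containing both $u_a$ and $u_b$ has a double pole at $u_a=u_b$, but its determinant has a double zero there. So the poles on the diagonals are at most simple. A symmetric function has no simple pole on a diagonal. This proves the claim, and the bound near the diagonals follows from the maximum principle.

By Cauchy's estimates, we may replace all these variables by their limits at a cost $O(d^A/L)$. The factors $\sin\pi\vp(u_a)$ are supplied by the massive holes in \eqref{ratio}. The restriction to generic $\bs z$ is removed by continuity.

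\subsection{Admissibility}

Let $\Phi$ be the product of all the limiting factors above, with $\vp=\vp_X$, other than $V$ and $\mathcal W_{\bs z}$. If $g$ is smooth and $g(0)=0$, then $\sum_ig(\alpha_i)$ and $\prod_i(1+g(\alpha_i))$ are bounded and admissible. This remains true for $g$ with values in a Banach algebra, depending smoothly on parameters. It covers $m_X$ acting on holomorphic functions, $\vp_X$, the mutual factors, $\mathfrak f$ and $\mathfrak r_0$. Composition with the holomorphic maps above preserves admissibility.

The only other terms come from $\mathfrak u$ in \eqref{soft}. They have the form $\exp\sum_ig(\alpha_i)\alpha_i\log\alpha_i$ with $g$ smooth, and likewise with $\beta_i$. Concavity of the entropy bounds the sum by $C\log(1+d)$, so the exponential is $O(d^A)$. The function $x\log x$ is $\frac12$-H\"older, and $r\partial_r$ produces sums of the same two kinds. Hence $\Phi$ is admissible, and \eqref{ff} follows.

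Finally, let $X$ be a threshold configuration for which $F_m$ avoids $\Z$ on $[-q,q]$. Then $\mathcal K$ may contain neighbourhoods of $z_\pm(X)-\ell_\pm$. At $\bs z=\bs z(X)$, every factor of $\Phi$ other than $\lim\mathcal D^2$ is non-zero, as stated before \eqref{calD}. \qed

\section{Asymptotics of sums over Young diagrams}\label{AD}

This appendix proves Proposition \ref{Psoft}. A function that is $2\gamma$-H\"older in two groups of variables is $\gamma$-H\"older in the first, with values in the $\gamma$-H\"older functions of the second. So it suffices to treat one Fermi point and an arbitrary fixed exponent $\gamma>0$, with $\tau$ small in terms of $\gamma$.

\subsection{Total variation and rank}

One has $|W_z|=W_{z,\bar z}$ and $|z|^2-\operatorname{Re}z^2\le2\tau^2$. Therefore
\begin{equation}\label{TV}
|\mathfrak M^{(M)}_{z,z}|\le CM^{2\tau^2}\,\mathfrak M^{(M)}_{z,\bar z},\qquad \sum_{|\Y|\le RL}|L^{-z^2}W_z(\Y)|\le CL^{2\tau^2}.
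\end{equation}
Let $\mathsf r$ be the number of diagonal boxes of $\Y$. By Z2), it increases at step $M$ with conditional probability at most $|z|^2/(|z|^2+M)$. So the mean of $2^{\mathsf r}$ under $\mathfrak M^{(M)}_{z,\bar z}$ is $O(M^{|z|^2})$. Hence the event $\mathsf r>\log^2M$ has probability $O(M^{-\infty})$.

The weights $d^A$ thus cost only powers of $\log M$. This gives iii), as well as $|\E_z^{(M)}[f]|\le CM^{3\tau^2}\|f\|_A$.

\subsection{Convergence of the complex averages}

Fix $\Y$ with $|\Y|=M$ and $\mathsf r\le\log^2M$. Cut it into its $\mathsf r$ arms, including the diagonal boxes, and its $\mathsf r$ legs. A standard tableau is determined by the word that records which piece contains each entry. So a uniform tableau is a uniform word with prescribed letter counts, conditioned on an event. By Z3) and Cauchy's determinant, this event has probability at least $M^{-\mathsf r^2}$.

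Let $M/2\le M'\le M$, and let $\Y'$ be the shape occupied by $1,\dots,M'$. We apply Hoeffding's inequality for sampling without replacement \cite{Ho}. Each piece of $\Y'$ has length within $M^{2/3}$ of $M'/M$ times its length in $\Y$, except with probability at most
\[
4\mathsf r\,M^{\mathsf r^2}\exp(-2M^{1/3})=O(M^{-\infty}).
\]
Outside this event, $|\Y/M-\Y'/M'|\le C\mathsf rM^{-1/3}$. By Z1) and \eqref{TV},
\[
\big|\E_z^{(M)}[f]-\E_z^{(M')}[f]\big|\le CM^{3\tau^2-\gamma/3}\|f\|_{A,\gamma}.
\]
We sum this over dyadic scales. For $3\tau^2\le\gamma/6$, the limit $\E_z$ exists and $|\E_z^{(M)}[f]-\E_z[f]|\le CM^{-\gamma/6}\|f\|_{A,\gamma}$. This proves i).

\subsection{The sum over the size}

Put $w=z^2$, so that $\operatorname{Re}w\ge-\tau^2$. For $\tau^2<\gamma$, the functional $\rho_w$ is bounded on $\gamma$-H\"older functions supported in $[0,R]$. The sum to be computed is
\[
L^{-w}\sum_{M\ge0}\frac{(w)_M}{M!}\,\E_z^{(M)}\big[f(\tfrac ML\sigma)\big].
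\]
Write $f=f(0)\ee^{-r}+f_1$. The first part gives $f(0)\big(L(1-\ee^{-1/L})\big)^{-w}=f(0)+O(1/L)$.

The function $\sigma\mapsto f_1(r\sigma)$ has norm $O(r^\gamma\ee^{-r/2})$. Also $(w)_M/M!=M^{w-1}(1/\Gamma(w)+O(1/M))$. So replacing $\E_z^{(M)}$ by $\E_z$, and $(w)_M/M!$ by its leading term, costs a negative power of $L$. What remains is a Riemann sum for $\Gamma(w)^{-1}\int r^{w-1}\E_z[f_1(r\sigma)]\dd r$.

The function $\E_z[f_1(r\sigma)]$ is $\frac\gamma2$-H\"older in $r$ and is $O(r^\gamma\ee^{-r/2})$. So the Riemann sum converges at a power rate. The integral converges in the norm $\|\cdot\|_{A,\gamma/2}$, hence commutes with $\E_z$. This proves ii). \qed

\section{Asymptotic behaviour of a model integral}\label{AE}

This appendix proves Lemma \ref{Losc}. By analytic continuation from $\operatorname{Re}w>0$, the functional $\rho_w$ is homogeneous and $\rho_w[\ee^{-br}]=b^{-w}$ for $\operatorname{Re}b>0$. In particular $\rho_w[r\partial_rg]=-w\rho_w[g]$, so all the fields $\mathcal V$ can be integrated by parts. For i), apply repeatedly the identity
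\[
\ee^{-\ii tH}=\frac\ii t\,\frac{\sum_{\mathcal V}(\mathcal VH)\,\mathcal V\ee^{-\ii tH}}{\sum_{\mathcal V}(\mathcal VH)^2},
\]
and note that the H\"older norm of $\ee^{-\ii tH}$ is $O(|t|)$.

For ii), put $\beta=\mathsf g+z_+^2+z_-^2$ and $\mathsf s=|\bs y|^2+r_++r_-$. Consider the dilation $(\bs y,r_\pm)\mapsto(\delta^{1/2}\bs y,\delta r_\pm)$. It multiplies $Q\,\dd\bs y\,\rho_{\bs z}$ by $\delta^\beta$. It turns $H/\delta$ into $H_0+O(\delta^{1/2})$, in $C^\infty$ on compact sets. Since $\sum(\mathcal VH_0)^2>0$ for $\mathsf s>0$, part i) applies to a dyadic shell $\mathsf s\asymp\delta$. The shell contributes $O(\delta^{\operatorname{Re}\beta}|t\delta|^{-l})$ for every $l$.

Let $\delta_0=|t|^{\epsilon-1}$. The shells with $\delta\ge\delta_0$ contribute $O(|t|^{-\infty})$ in total. On $\mathsf s\lesssim\delta_0$, replace $f$ by $f(0)$ and $H$ by $H_0$. After dilation, the error is bounded by
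\[
C\delta_0^{\operatorname{Re}\beta}|t|^\epsilon\big(\delta_0^{1/2}+|t|\delta_0^{3/2}\big).
\]
For small $\epsilon$ this is $O(|t|^{-\operatorname{Re}\beta-1/4})$.

It remains to remove the cut-off from the model integral. Insert a factor $\ee^{-\epsilon'\mathsf s}$. The shell estimates are uniform in $\epsilon'>0$, and the complete integral equals
\[
C_Q(\ii bt+2\epsilon')^{-\mathsf g}\prod_\pm(\ii b_\pm t+\epsilon')^{-z_\pm^2}.
\]
Letting $\epsilon'\to0$ proves the case $j=0$. A derivative in $t$ inserts the factor $-\ii H$, which is $O(\delta)$ on each shell. The same argument then gives the case $j=1$. \qed

\end{document}
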